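\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}

\def\R{\mathbb R}
\def\Hy{\mathbb H}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Isom{Isom}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in $\Isom(\Hy^n)$ and let $R$ be the subgroup generated by its reflections. Meiri showed that $\Gamma/R$ is non-amenable when $\Gamma$ is the group of an integral quadratic form and $n\ge 92$. We prove that for large $n$ and for every lattice, arithmetic or not, $\Gamma/R$ is almost as large as $\Gamma$: it acts on $\Hy^n$ as a Zariski dense group with critical exponent at least $n-1-e^{-cn}$. For cocompact $\Gamma$ and even $n$ it has the $\ell^2$-Betti numbers of $\Gamma$, up to an exponentially small relative error. The main step is that every discrete reflection group in $\Hy^n$ has critical exponent at most $\frac{n-1}{2}+e^{-cn}$. This bound is optimal apart from the value of $c$.
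\end{abstract}

\title{On the size of the reflective quotient in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in the isometry group of the hyperbolic space $\Hy^n$, and let $R$ be the normal subgroup generated by the reflections in $\Gamma$. The mirrors of $R$ cut $\Hy^n$ into chambers. If $A$ is the stabilizer in $\Gamma$ of one chamber, then $\Gamma=R\rtimes A$. Thus the reflective quotient $\Gamma/R\cong A$ is itself a discrete group of isometries. The size of a discrete group $G$ is measured by its critical exponent $\delta(G)$, the abscissa of convergence of $\sum_{g\in G}e^{-s\dist(o,go)}$. It is at most $n-1$, with equality for lattices. Put $\rho:=\frac{n-1}{2}$. By Theorem 2.17 of \cite{Su2}, whose proof is unaffected by torsion, the bottom of the $L^2$-spectrum is
\begin{equation}\label{eq sullivan}
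\lambda_0(G\backslash\Hy^n)=\rho^2-\max(\delta(G)-\rho,0)^2.
\end{equation}

Vinberg \cite{Vi1} showed that $\Gamma/R$ is infinite if $n\ge30$ and $\Gamma$ is cocompact or arithmetic. Prokhorov \cite{Pr} and Khovanskii \cite{Kh} did the same for all lattices when $n\ge996$. Recent preprints of Guo and Zheng \cite{GZ} and of Kolpakov \cite{Ko} lower $996$ to $82$ and to $58$. An infinite quotient may still be amenable, as in Conway's example \cite{Co} with $n=25$, and Sarnak asked whether this can happen in arbitrarily large dimensions. Meiri \cite{Me} proved that for the group of an integral quadratic form with $n\ge92$ the quotient contains a non-abelian free group, deduced that $\lambda_0(R\backslash\Hy^n)>0$, and announced an extension to number fields. Another approach to the arithmetic case, through quasi-reflective groups, is described in \cite{Be}. For an even form one can also divide only by the reflections in vectors of norm $2$. That quotient is not virtually solvable for $n\ge26$ \cite{BM}, and it acts irreducibly for $n\ge45$ \cite{GM}.

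These results on non-amenability concern arithmetic lattices, and they do not compare the size of the quotient with that of $\Gamma$. Our main theorem makes this comparison for every lattice.

\begin{thm}\label{thm main}
There are absolute constants $n_0$ and $c>0$ such that the following holds for every $n\ge n_0$ and every lattice $\Gamma$ in $\Isom(\Hy^n)$.
\begin{enumerate}
\item The group $A\cong\Gamma/R$ satisfies
$$\delta(A)\ge n-1-e^{-cn}.$$
In particular, it contains a non-abelian free group, and its Zariski closure contains $\mathrm{SO}_0(n,1)$.
\item If $\Gamma$ is cocompact and $n$ is even, then $b^{(2)}_k(\Gamma/R)=0$ for $k\ne n/2$, and
$$b^{(2)}_{n/2}(\Gamma/R)=(1+\vartheta)\,\frac{2\vol(\Gamma\backslash\Hy^n)}{\vol(S^n)},\qquad |\vartheta|\le e^{-cn}.$$
\end{enumerate}
\end{thm}

The fraction in (2) equals $b^{(2)}_{n/2}(\Gamma)$. So, among these lattices, the abstract group $\Gamma/R$ determines the dimension and almost determines the covolume. Theorem \ref{thm main} rests on a spectral gap for all reflection groups, finitely generated or not.

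\begin{thm}\label{thm gap}
There are absolute constants $n_0$ and $c>0$ such that, for $n\ge n_0$, every discrete group $W$ generated by reflections of $\Hy^n$ satisfies
$$\lambda_0(W\backslash\Hy^n)\ge\frac{(n-1)^2}{4}-e^{-2cn}\qquad\text{and}\qquad\delta(W)\le\frac{n-1}{2}+e^{-cn}.$$
On the other hand, for every $n\ge3$ some such $W$ has $\delta(W)\ge\frac{n-1}{2}+4^{-n}$.
\end{thm}

Thus the number $\lambda_0(R\backslash\Hy^n)$, shown to be positive in \cite{Me}, is exponentially close to its largest possible value $\lambda_0(\Hy^n)$.

Theorem \ref{thm gap} has content even when the mirrors are disjoint. Phillips and Sarnak \cite{PS} for $n\ge4$, and Doyle \cite{Doy} for $n=3$, proved that the dimensions of limit sets of classical Schottky groups are bounded away from $n-1$. The fundamental polyhedron of such a group $G$ is a chamber of a reflection group $W$. Restricting functions to it gives $\lambda_0(G\backslash\Hy^n)\ge\lambda_0(W\backslash\Hy^n)$. Since $\delta(G)$ is the Hausdorff dimension of the limit set \cite{Su1}, we obtain:

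\begin{corol}
For $n\ge n_0$, the limit set of a classical Schottky group in $\Hy^n$ has Hausdorff dimension at most $\frac{n-1}{2}+e^{-cn}$.
\end{corol}

The analytic input to Theorem \ref{thm gap} is a Hardy inequality whose constant does not depend on the order of the group. A \emph{test function} on a closed polyhedron is a compactly supported Lipschitz function, with no boundary condition.

\begin{prop}\label{prop hardy}
For every $N$ there is $c_N>0$ such that the following holds when $n$ is large in terms of $N$. Let $P$ be a chamber of a finite reflection group in $\Hy^n$, and let $p\in\Hy^n$ lie on all but at most $N$ of the hyperplanes bounding $P$. Then every test function $f$ on $P$ satisfies
$$\int_P\left(|\nabla f|^2-\rho^2f^2\right)\ge c_N\,n^2\int_P\frac{f^2}{\cosh^2\dist(\cdot,p)}.$$
\end{prop}

\noindent{\bf Remark.} The constants are effective, but the resulting $n_0$ is large and we have not computed it. In particular, we do not improve the numerical thresholds quoted above.

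\medskip
\noindent{\bf Remark.} Several tools are borrowed. We use the IMS localization formula \cite{Si}. Cutoffs which charge almost all of the localization error to one side appear in the work of Vugalter and Zhislin \cite{VZ}. The link between critical exponents and the conformal Laplacian is that of Schoen--Yau and Nayatani, see \cite{Na}. The passage from Theorem \ref{thm gap} to Theorem \ref{thm main}(1) is Brooks' volume growth argument \cite{Br}. Volumes near the boundary of a Coxeter polytope were studied in fixed dimension by Raimbault \cite{Ra}.

\section{Proof of Theorem \ref{thm main}}\label{sec main}

\noindent{\bf Preliminaries.}
The letters $c$ and $C$ denote positive absolute constants which may change from line to line, and $n$ is assumed to be large. We realize $\Hy^n$ as $\{x\in\R^{n,1}\mid(x,x)=-1,\ x_0>0\}$. For the standard facts on reflection groups see \cite{Vi2} and \cite{Hu}.

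Let $W$ be a discrete reflection group and let $P$ be a closed chamber. The hyperplanes $H_i$ bounding $P$ are its \emph{walls}, and the sets $P\cap H_i$ are its \emph{facets}. We refer to a wall by its index. Its \emph{root} is the unit vector $e_i$ with $(x,e_i)=\sinh\dist(x,H_i)$ for $x\in P$. For $i\ne j$, either $(e_i,e_j)=-\cos(\pi/m_{ij})$ with an integer $m_{ij}\ge2$, or $(e_i,e_j)\le-1$. Two walls are \emph{adjacent} if their roots are not orthogonal. The group generated by the reflections in a set $S$ of walls is denoted by $W_S$.

A finite set of walls is \emph{spherical} if its Gram matrix is positive definite. We call it \emph{degenerate} if it is a connected affine diagram or a pair with $(e_i,e_j)\le-1$. We call it \emph{elementary} if each connected component is spherical or degenerate. Subsets of elementary sets are elementary. The next lemma includes a Margulis lemma for reflections which is uniform in the dimension.

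\begin{lemma}\label{lem elementary}
There are absolute constants $c_0,\varepsilon_0\in(0,1)$ with the following properties.
\begin{itemize}
\item[(a)] An elementary set has at most $2n$ members, each adjacent to at most four others. Each of its degenerate subsets is a component.
\item[(b)] If $T$ is degenerate, and every member of a finite set $S$ lies in $T$ or is orthogonal to $T$, then $S$ is elementary.
\item[(c)] Every non-elementary finite set has a non-elementary subset $T_0$ with $|T_0|\le10$, for which some convex combination $v$ of the roots of $T_0$ satisfies $(v,v)\le-c_0$ and $(v,e_k)\le0$ for all walls $k$.
\item[(d)] The walls within distance $\varepsilon_0$ of a point form an elementary set.
\end{itemize}
\end{lemma}

\begin{proof}
Proper subsets of a degenerate set are spherical, and a spherical set has at most $n$ members. With the lists of spherical and affine diagrams this gives (a). In (b), the roots of $T$ span a non-zero vector $u$ with $(u,u)\le0$. The form is positive semidefinite on $u^\perp$, so the components of $S\setminus T$ are spherical or affine.

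In (c), some component has at least three members and is not positive semidefinite. Suppose that it contains $i,j$ with $(e_i,e_j)\le-\cos(\pi/7)$. Choose a third member $k$ adjacent to one of them and put $T_0:=\{i,j,k\}$. The vector $e_i+e_j+\frac12e_k$ has square at most $\frac74-2\cos(\pi/7)<-\frac1{20}$. Otherwise all labels $m_{ij}$ in the component are at most $6$, and we let $T_0$ be a minimal subset which is not positive semidefinite. It is connected and $|T_0|\ge 3$. Its Gram matrix is non-singular, since a kernel vector could be used to remove a coordinate from a negative vector. So $T_0$ is a hyperbolic Coxeter diagram in the sense of \cite[6.8]{Hu}, and $|T_0|\le10$ by \cite[6.9]{Hu}. This leaves finitely many diagrams.

In both cases the least eigenvalue of the Gram matrix of $T_0$ is at most $-10c_0$, for an absolute $c_0>0$. By the Perron--Frobenius theorem it has a non-negative eigenvector. Normalized to have sum $1$, this eigenvector gives $v$.

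Finally, $(v,v)+(v,x)^2\ge0$ for $x\in\Hy^n$, this being the square of the tangent vector $v+(v,x)x$. Hence (d) holds when $\sinh^2\varepsilon_0<c_0$.
\end{proof}

For a test function $f$ on $P$ put
$$Q(f):=\int_P\left(|\nabla f|^2-\rho^2f^2\right).$$
Since $W\backslash\Hy^n=P$, the infimum of $Q(f)/\int_Pf^2$ is $\lambda_0(W\backslash\Hy^n)-\rho^2$. In the rest of this section $W=R$, the group $A$ is the stabilizer of $P$, and we assume Theorem \ref{thm gap}.

\medskip
\noindent{\bf Step A:} We prove part (1). Let $o$ be an interior point of $P$ with trivial stabilizer in $\Gamma$, and let $\Omega$ be the Dirichlet domain of $\Gamma$ at $o$. Then $\Omega\subseteq P$ and $P=A\Omega$. Suppose that $\delta(A)<s<n-1$. The part of $\Omega$ at distance more than $t$ from $o$ has volume $O_\Gamma(e^{-(n-1)t})$, because $\Gamma\backslash\Hy^n$ is compact outside finitely many cusps. Hence
$$\int_Pe^{-s\dist(o,x)}\,dx\le\sum_{a\in A}e^{-s\dist(o,ao)}\int_\Omega e^{s\dist(o,x)}\,dx<\infty.$$
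So $f:=e^{-s\dist(o,\cdot)/2}$ lies in $L^2(P)$, and $|\nabla f|=\frac s2f$. Truncating $f$ gives $\lambda_0(R\backslash\Hy^n)\le s^2/4$. By Theorem \ref{thm gap},
$$\delta(A)\ge2\sqrt{\rho^2-e^{-2cn}}\ge n-1-e^{-cn}.$$

A discrete group with a finite limit set has exponent at most $\rho$. One which preserves a proper totally geodesic subspace has exponent at most $n-2$. So $A$ is of neither kind. It therefore contains a Schottky group of rank two, and its Zariski closure contains $\mathrm{SO}_0(n,1)$ by \cite{CG}.

\medskip
\noindent{\bf Step B:} Let $\Gamma$ be cocompact. Both sides of the formula in part (2) are multiplied by the index on passing to a subgroup $R\rtimes A_0$ of finite index. So we may assume that $A$ is torsion-free. Then $M:=A\backslash P$ is a compact aspherical manifold with corners. Let $V_d$ be the total volume of its $d$-dimensional faces; thus $V_n=\vol(\Gamma\backslash\Hy^n)$.

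\begin{lemma}\label{lem faces}
For $1\le d\le n$ we have $V_{d-1}\le Cn^2e^{-cd}\,V_d$.
\end{lemma}

\begin{proof}
Let $x\in P$, let $r>0$, and let $S$ be the set of walls within distance $r$ of $x$. Folding by $W_S$ maps the closed $r$-ball about $x$ into its own intersection with $P$, which meets no other wall. So every mirror which meets this ball is a mirror of $W_S$.

Put $\varepsilon:=\varepsilon_0/2$. For $x\in\Hy^n$ let $W_x$ be generated by the reflections in the mirrors within distance $\varepsilon$ of $x$. By the above, it is conjugate to $W_S$ for an elementary $S$. There are no affine components, since $\Gamma$ has no parabolic elements. Call an irreducible factor of $W_x$ a \emph{pencil} if it has two generators and more than six mirrors. The remaining factors have at most $Cn^2$ mirrors in total.

A \emph{flat} is a non-empty intersection of mirrors, or $\Hy^n$ itself. Let $x$ lie in a $d$-flat $L$ and in no smaller flat. Let $\nu(x,r)$ be the number of $(d-1)$-flats $K\subset L$ within distance $r$ of $x$. Then
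\begin{equation}\label{eq fermi}
\int\nu(x,r)\,dx=(n-d+1)\,V_{d-1}\int_0^r\cosh^{d-1}t\,dt,
\end{equation}
where $x$ runs over the $d$-faces of $M$. Indeed, both sides measure the $\Gamma$-orbits of pairs $(x,K)$. On the left we move $x$ into $P$; its stabilizer fixes $L$ pointwise. On the right we move into $P$ the foot $z$ of the perpendicular from $x$ to $K$, together with an initial piece of the segment $[z,x]$. This piece lies in one of the $n-d+1$ faces of dimension $d$ at $z$, and $dx=\cosh^{d-1}t\,dz\,dt$ with $t=\dist(z,x)$.

Each $K$ counted by $\nu(x,\varepsilon)$ is $L\cap H$ for a mirror $H$ of $W_x$. Call $K$ \emph{bad for $x$} if $H$ can be taken from a pencil none of whose mirrors contains $L$, and \emph{good} otherwise. A pencil with a mirror containing $L$ produces at most one $K$. So at most $Cn^2$ flats are good.

If no mirror of a pencil contains $L$, then its mirrors $H$ are perpendicular to $L$. So $L\cap H$ determines $H$, and $\dist(x,L\cap H)=\dist(x,H)$. The numbers $\sinh\dist(x,H)$ have the form $a|\sin\theta|$ or $a|\sinh\theta|$, where $\theta$ runs over an arithmetic progression, taken modulo $\pi$ in the first case. The interval of $\theta$ on which the distance is at most $\varepsilon$ is at most $C$ times as long as the one on which it is at most $\varepsilon/2$. Therefore
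$$\nu(x,\varepsilon)\le C\nu(x,\varepsilon/2)+Cn^2.$$
Integrate this using (\ref{eq fermi}). If $d$ is at least an absolute constant $d_0$, the first term on the right contributes at most half of the left side, and the lemma follows.

Now let $d<d_0$. Let $z$ be interior to a $(d-1)$-face of $P$, let $J$ be the set of $n-d+1$ walls through $z$, and let $S$ be the set of walls within distance $2\varepsilon$ of $z$. The roots of $S$ are linearly independent, so $|S\setminus J|\le d$. As $n$ is large, some $i\in J$ is adjacent to no member of $S\setminus J$. Let $L$ be the intersection of the walls in $J\setminus\{i\}$, and put $K:=L\cap H_i$. Let $x\in L$ be as above, with foot $z$ and $\dist(x,z)\le\varepsilon$. We claim that $K$ is good for $x$.

Otherwise $K=L\cap H$, where $H$ belongs to a pencil $\Pi$ of $W_x\le W_S$ with no mirror containing $L$. In a finite irreducible reflection group of rank at least $3$, a product of two reflections has order at most $5$. So $\Pi$ lies in a two-generator factor of $W_S$. Since $H$ contains $K$ but not $L$, this is the factor of $i$. Its other wall $k$ is adjacent to $i$, so $k\in J$ and $H_k\supseteq L$. Then $H_k$ is a mirror of $W_x$ whose root lies in the plane of the roots of $\Pi$. So $H_k$ belongs to $\Pi$, a contradiction.

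Counting only good pairs in (\ref{eq fermi}) gives $\varepsilon V_{d-1}\le Cn^2V_d$. This suffices, since $d$ is bounded.
\end{proof}

\noindent{\bf Step C:} We prove part (2). Lemma \ref{lem faces} gives $V_{n-k}\le(Cn^2e^{-cn/2})^kV_n$, so $\sum_{d<n}V_d\le e^{-cn}V_n$ with a smaller $c$. In curvature $-1$ and for totally geodesic faces, the Gauss--Bonnet formula \cite{AW} reads
$$\chi(M)=\sum_{j=0}^{n/2}\frac{2(-1)^j}{\vol(S^{2j})}\sum_{\dim F=2j}\gamma(F)\vol(F).$$
Here $\gamma(F)\in(0,1]$ is the normalized exterior angle at the face $F$, and $\gamma(M)=1$. For large $n$ we have $\vol(S^n)\le\vol(S^{d})$ for all $d\le n$. Hence
\begin{equation}\label{eq euler}
(-1)^{n/2}\chi(A)=(1+\vartheta)\frac{2V_n}{\vol(S^n)},\qquad|\vartheta|\le e^{-cn}.
\end{equation}

Let $\Gamma'$ be a torsion-free, orientation-preserving normal subgroup of finite index in $\Gamma$. Put $R':=R\cap\Gamma'$ and $X:=R'\backslash\Hy^n$. By Theorem \ref{thm gap}, $\delta(R')<n/2$. Carron and Pedon \cite{CP} proved that, for even $n$, a hyperbolic $n$-manifold with exponent less than $n/2$ has no non-zero $L^2$ harmonic $k$-forms for $k\ne n/2$. Since $X$ is a normal cover of a closed manifold, its reduced simplicial $\ell^2$-cohomology vanishes in these degrees \cite{Dod}.

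Triangulate $M$ compatibly with its faces, and lift the triangulation to $P$ and $X$. As $P$ is the quotient of $X$ by the finite group $R/R'$, the $\ell^2$-cochain complex of $P$ is a direct summand of that of $X$. Hence $b_k^{(2)}(A)=0$ for $k\ne n/2$. Part (2) now follows from (\ref{eq euler}) and $\chi(A)=\sum_k(-1)^kb_k^{(2)}(A)$.

\section{Proof of Theorem \ref{thm gap}}\label{sec gap}

\noindent{\bf Preliminaries.}
By (\ref{eq sullivan}), the first assertion amounts to $Q(f)\ge-e^{-2cn}\int_Pf^2$ for all test functions $f$. We say that $f$ \emph{touches} a wall if it does not vanish identically on its facet. If $f$ touches only walls of $S$, then its extension by zero is a test function on the chamber of $W_S$ containing $P$. A test function touches finitely many walls, so we may assume that $P$ has finitely many walls.

\begin{lemma}\label{lem positive}
If the walls touched by $f$ form an elementary set $S$, then $Q(f)\ge0$.
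\end{lemma}

\begin{proof}
If $S$ has an affine component, then $W_S$ fixes a non-zero isotropic vector $u$, and we put $\phi(x):=|(x,u)|^{-\rho}$. Otherwise $W_S$ preserves a point or a geodesic. We then put $\phi:=\cosh^{-\rho}t$, where $t$ is the distance to it. In the three cases $-\Delta\phi/\phi$ equals
$$\rho^2,\qquad\rho^2+\frac{\rho(\rho+1)}{\cosh^2t},\qquad\rho^2+\frac{\rho^2}{\cosh^2t}.$$
On each facet either $f$ or the normal derivative of $\phi$ vanishes. So
$$\int_P|\nabla f|^2\ge\int_P\nabla\phi\cdot\nabla(f^2/\phi)=\int_P\frac{-\Delta\phi}{\phi}f^2\ge\rho^2\int_Pf^2.\qedhere$$
\end{proof}

We shall split $f$ into pieces to which this lemma applies. Given Lipschitz functions $\theta_i:P\to[0,\pi/2]$ indexed by a finite set $I$, put $\chi_S:=\prod_{i\in S}\cos\theta_i\prod_{i\in I\setminus S}\sin\theta_i$ for $S\subseteq I$. Then $\sum_S\chi_S^2=1$, and direct expansion gives the localization formula
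\begin{equation}\label{eq ims}
Q(f)=\sum_{S\subseteq I}Q(\chi_Sf)-\int_Pf^2\sum_{i\in I}|\nabla\theta_i|^2.
\end{equation}
Step A applies it directly and loses $Cn$. Step B shows that in the places where a cut is needed there is a gain of order $n^2$. Step C uses this gain to pay for all but an exponentially small part of the loss.

\medskip
\noindent{\bf Step A:} Use (\ref{eq ims}) with $\theta_i:=\frac\pi2\min(\dist(\cdot,H_i)/\varepsilon_0,1)$ for all walls $i$. The function $\chi_Sf$ touches only walls of $S$, and it is zero unless $S$ is elementary. At almost every point at most $2n$ of the gradients $\nabla\theta_i$ are non-zero. Therefore $Q(f)\ge-Cn\int_Pf^2$.

For large $n$ this gives $\lambda_0(W\backslash\Hy^n)>0$, so $P$ has infinite volume. Having finitely many walls, $P$ then contains a neighborhood of some ideal point. We put this point at $\infty$ in the upper half-space model, and write $y$ for the height of a point $z$. Each wall is now a hemisphere, with center $a_i$ and radius $r_i$, and $P$ lies outside all of them. Define
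$$d_i(z):=|z-a_i|-r_i,\qquad b_i:=\frac1{r_i},\qquad h_i(z):=\frac{|z-a_i|^2-r_i^2}{2r_i}.$$
On $P$, the function $d_i$ is the Euclidean distance to $H_i$, and $h_i=d_i(1+\frac12b_id_i)$. We denote the Euclidean gradient by $\partial$; thus $|\partial h_i|=1+b_id_i$ and $|\nabla d_i|=y$. For a formal combination $w=\sum w_ie_i$ put $h_w:=\sum w_ih_i$ and $b_w:=\sum w_ib_i$. Since $2r_ir_j(e_i,e_j)=r_i^2+r_j^2-|a_i-a_j|^2$, we have
\begin{gather}
\partial h_v\cdot\partial h_w=(v,w)+h_vb_w+h_wb_v,\label{eq gram}\\
h_w(z')=h_w(z)+\partial h_w(z)\cdot(z'-z)+\tfrac12b_w|z'-z|^2.\label{eq taylor}
\end{gather}

Put $\Lambda:=5/c_0$ and $D:=2\Lambda+6$. We record two facts about a point $z\in P$.
\begin{itemize}
\item[(i)] If every $i\in S$ has $d_i(z)\le\ell$ and $r_i\ge\Lambda\ell$, then $S$ is elementary.
\item[(ii)] The facet of $i$ has a point within Euclidean distance $2d_i(z)$ of $z$.
\end{itemize}
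If (i) failed, the vector $v$ of Lemma \ref{lem elementary}(c) would satisfy $|\partial h_v(z)|^2\le-c_0+4/\Lambda<0$. For (ii), take the foot of the hyperbolic perpendicular from $z$ to $H_i$. It lies in $P$, since $(e_i,e_k)\le0$ for $k\ne i$. It also lies on the geodesic arc from $z$ to its mirror image $z^*$. This arc is a segment or less than a semicircle, and $|z-z^*|\le2d_i(z)$.

Call a set $I$ of walls \emph{$\ell$-sparse} if $\{i\in I\mid d_i(z)\le\ell\}$ is elementary for every $z\in P$. The set of all walls is $\ell$-sparse for small $\ell$. Otherwise, by compactness, the functions $h_i$ of some non-elementary set would have a common zero, and (\ref{eq gram}) would contradict Lemma \ref{lem elementary}(c).

\medskip
\noindent{\bf Step B:} This step provides the gain.

\begin{lemma}\label{lem shell}
Let $I$ be $1$-sparse, and let $B$ be a closed Euclidean ball of radius $D$ centered on $\{y=0\}$. Suppose that the walls of $I$ whose facets meet $B$ form a non-elementary set. Let $j\in I$ and
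$$U:=P\cap B\cap\{\tfrac14\le d_j\le\tfrac34\}.$$
If a test function $g$ vanishes outside $U$ and touches only walls of $I$, then $Q(g)\ge cn^2\int_Py^2g^2$.
\end{lemma}

\begin{proof}
We may assume that $B$ is centered at $0$. Apply Lemma \ref{lem elementary}(c) to the walls of $I$ whose facets meet $B$, obtaining $T_0$ and $v$. For $t\in T_0$ choose $z_t\in B\cap P\cap H_t$. Let $E$ be the totally geodesic subspace cut out of the hyperboloid by the span of the roots of $T_0$. It meets every wall of $T_0$, and it is contained in every wall orthogonal to $T_0$.

\smallskip
\emph{Claim 1. There is $p\in E$ with $\cosh\dist(z,p)\le C/y$ for all $z\in P\cap B$.}

A positive multiple of $-v$ is a point of $E\cap P$. As $I$ is $1$-sparse, some wall of $T_0$ is at Euclidean distance more than $1$ from this point. So $E$ has Euclidean diameter more than $1$: it is vertical, or it is a hemisphere of radius more than $\frac12$. By (i) with $\ell=2D$, some wall of $T_0$ has radius less than $2D\Lambda$. That wall meets both $B$ and $E$, so $E$ has a point of norm at most $D+4D\Lambda$. Moving upwards in $E$ if necessary, we reach a point $p$ of height at least $\frac12$ with $|p|\le C$. This proves Claim 1.

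\smallskip
Put $\alpha:=1/(400D^2)$.

\emph{Claim 2. Let $z\in U$ and let $w$ be a non-negative combination of roots with}
$$(w,e_j)=0,\qquad(w,w)\le\alpha^2,\qquad h_w(z)\le\alpha^2(1+b_w).$$
\emph{Then $h_w\le\frac14$ on $B$.}

At $z$, Equation (\ref{eq gram}) gives $|\partial h_w|\le2\alpha(1+b_w)$ and $h_jb_w\le|\partial h_j||\partial h_w|$. Also $h_j\ge\frac12d_j|\partial h_j|\ge\frac18|\partial h_j|$. Hence $b_w\le16\alpha(1+b_w)$, and so $b_w\le32\alpha\le1$. By (\ref{eq taylor}), on $B$ we have $h_w\le2\alpha^2+8D\alpha+64D^2\alpha\le\frac14$.

\smallskip
\emph{Claim 3. There are absolute constants $\tau>0$ and $N$ with the following property. If $z\in U$, $S\subseteq I$ and $d_k(z)\le\tau$ for all $k\in S$, then $S$ is spherical and $p$ lies on all but at most $N$ of its walls.}

We shall take $\tau\le\alpha^2$. Then $j\notin S$, the set $S\cup\{j\}$ is elementary, and
\begin{equation}\label{eq near}
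h_k(z)\le\tau(1+b_k)\qquad(k\in S).
\end{equation}

Suppose that $S$ has a degenerate component $T$. By Lemma \ref{lem elementary}(a), $j$ is orthogonal to $T$. Fix $k\in T$. We construct a non-negative combination $w$ of the roots of $T$ with $w_k=1$, $(w,w)\le\alpha^2$ and $\sum w_l\le C_1$, where $C_1\ge1$ is absolute. If $T$ is a pair, take the sum of its roots. Otherwise let $u=\sum u_le_l$ be the positive null vector of the affine diagram, with $u_k=1$. By the classification $u_l\le C$, and at most $Cm$ vertices and edges lie within graph distance $m\ge1$ of $k$. Put $s_l:=\max(0,1-\dist_T(k,l)/m)$ and $w:=\sum s_lu_le_l$. Then $\sum w_l\le Cm$ and
$$(w,w)=\sum_{l<l'}|(e_l,e_{l'})|\,u_lu_{l'}(s_l-s_{l'})^2\le C/m,$$
so a large absolute $m$ will do.

Set $\tau:=\alpha^2/C_1$. By (\ref{eq near}), Claim 2 applies to $w$. Since $z_t\in P$, we get $d_k(z_t)\le h_k(z_t)\le h_w(z_t)\le\frac14$ for all $t\in T_0$. This holds for every $k\in T$, so $T\cup\{t\}$ is elementary by sparseness. Thus each $t\in T_0$ lies in $T$ or is orthogonal to $T$. By Lemma \ref{lem elementary}(b), $T_0$ is elementary, which is false. Hence $S$ is spherical.

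For $t\in T_0$ let $S_t$ be the set of $k\in S$ which are orthogonal to $j$ and satisfy $d_k(z_t)>1$. Suppose that $|S_t|\ge\alpha^{-2}$, and put
$$w:=\frac1{|S_t|}\sum_{k\in S_t}\frac{e_k}{1+b_k}.$$
Distinct roots have non-positive products, so $(w,w)\le\alpha^2$. By (\ref{eq near}), $h_w(z)\le\alpha^2$. But $h_k(z_t)\ge\frac12(1+b_k)$ for $k\in S_t$, so $h_w(z_t)\ge\frac12$, contrary to Claim 2. Hence $|S_t|<\alpha^{-2}$.

The walls $k\in S$ with $d_k(z_t)\le1$ form an elementary set together with $t$, so at most five of them are not orthogonal to $t$. At most four walls of $S$ are adjacent to $j$. Thus all but at most $N:=4+10(5+\lceil\alpha^{-2}\rceil)$ walls of $S$ are orthogonal to $T_0$, and these contain $p$. This proves Claim 3.

\smallskip
Now apply (\ref{eq ims}) to $g$ with $\theta_k:=\frac\pi2\min(d_k/\tau,1)$ for $k\in I$. By sparseness, $\sum|\nabla\theta_k|^2\le Cny^2$. The function $\chi_Sg$ touches only walls of $S$, and if it is non-zero then Claim 3 applies to $S$. Proposition \ref{prop hardy} for $W_S$ and Claim 1 give $Q(\chi_Sg)\ge cn^2\int y^2(\chi_Sg)^2$. Summing, $Q(g)\ge(cn^2-Cn)\int y^2g^2$.
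\end{proof}

\noindent{\bf Step C:} We now remove walls, one dyadic scale at a time. Let $\kappa:=c_1n\ge1$, where $c_1$ is a small absolute constant. Put
$$\theta(s):=\frac\pi2\cdot\frac{e^{-4\kappa|s-1/2|}-e^{-\kappa}}{1-e^{-\kappa}}\qquad\text{for }\tfrac14\le s\le\tfrac34,$$
and $\theta(s):=0$ otherwise. Then $\theta(\frac12)=\frac\pi2$ and $\theta'^2\le C\kappa^2(\sin^2\theta+e^{-2\kappa})$.

Let $g$ be a test function and $j$ a wall. The function $g\cos\theta(d_j)$ vanishes on $\{d_j=\frac12\}$. So it is the sum of a test function $g^{\rm in}$ vanishing on $\{d_j\ge\frac12\}$ and a test function $g^{\rm out}$ vanishing on $\{d_j\le\frac12\}$. To \emph{cut $g$ along $j$} means to replace it by these two pieces. By (\ref{eq ims}),
$$Q(g)=Q(g^{\rm in})+Q(g^{\rm out})+Q(g\sin\theta(d_j))-\int_P\theta'(d_j)^2y^2g^2.$$
Suppose that Lemma \ref{lem shell} applies to $g\sin\theta(d_j)$, with some ball $B$. If $c_1$ is small, the third term absorbs the part of the last one which involves $\sin^2\theta$. Since $y\le D$ on $B$, we are left with
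\begin{equation}\label{eq cut}
Q(g)\ge Q(g^{\rm in})+Q(g^{\rm out})-Cn^2e^{-2\kappa}\int_{P\cap\{y\le D,\ d_j\le1\}}y^2g^2.
\end{equation}

\begin{lemma}\label{lem scale}
Let $I$ be $\ell$-sparse and let $f$ touch only walls of $I$. Then there are a $2\ell$-sparse set $I'\subseteq I$ and a test function $f'$ touching only walls of $I'$, such that $|f'|\le|f|$ and
$$Q(f)\ge Q(f')-Cn^3e^{-2\kappa}\int_{P\cap\{y\le D\ell\}}(y/\ell)^2f^2.$$
\end{lemma}

\begin{proof}
Dilations are isometries, so we may take $\ell=1$. Let $B_t$ be the closed ball of radius $D$ about $a_t$. Call $t\in I$ \emph{crowded} if $r_t<2\Lambda$ and the walls of $I$ whose facets meet $B_t$ form a non-elementary set. Let $I'$ consist of the other members of $I$.

To see that $I'$ is $2$-sparse, let $z\in P$ and $S:=\{i\in I'\mid d_i(z)\le2\}$. If all radii in $S$ are at least $2\Lambda$, then $S$ is elementary by (i). Otherwise some $t\in S$ has $r_t<2\Lambda$. By (ii), the facets of all members of $S$ meet $B_t$. As $t$ is not crowded, $S$ is elementary.

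We cut in two rounds. First list the crowded walls. Cut $f$ along the first, cut the outer piece along the second, and so on. The last outer piece $f'$ touches only walls of $I'$. The inner piece made at $t$ vanishes outside $B_t$. In the second round we take each $j\in I$ in turn and cut along it every current piece other than $f'$.

Equation (\ref{eq cut}) holds for all these cuts: in the first round $\{d_t\le1\}\subseteq B_t$, and in the second round each piece vanishes outside $B_t$ for some crowded $t$. At every stage the pieces are bounded by $|f|$ and are non-zero on disjoint sets. So a point $z$ contributes to the error at most twice for each $j\in I$ with $d_j(z)\le1$. There are at most $2n$ such $j$.

Finally, let $g$ be a piece left by the second round, with $g(z)\ne0$. It can touch a wall $j$ only if it descends from the inner piece of the second-round cut along $j$, and then $d_j(z)\le\frac12$. By sparseness and Lemma \ref{lem positive}, $Q(g)\ge0$. The lemma follows.
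\end{proof}

Start with an $\ell_0$ for which the set of all walls is $\ell_0$-sparse, and apply Lemma \ref{lem scale} with $\ell=\ell_0,2\ell_0,4\ell_0,\dots$. For large $\ell$ all the walls are within Euclidean distance $\ell$ of one point of $P$. An $\ell$-sparse set is then elementary, and the remaining function has $Q\ge0$. For each $y$, the sum of $(y/\ell)^2$ over the scales $\ell\ge y/D$ is at most $2D^2$. Hence
$$Q(f)\ge-Cn^3e^{-2c_1n}\int_Pf^2,$$
which proves the first assertion of Theorem \ref{thm gap}.

\medskip
\noindent{\bf Step D:} It remains to construct the example. Let $n\ge3$. A maximal packing of unit balls in a large flat torus of dimension $n-1$ and volume $V$ has density at least $2^{1-n}$. Lift it to $\R^{n-1}$, and let $W$ be generated by the reflections in the hemispheres over the balls. Put $\eta:=4^{-n}$, $g:=\min(y,1/y)^\eta$ and $f:=y^\rho g$. Over one period of $P$ we have $\int f^2\le V/\eta$. Since $-\Delta y^\rho=\rho^2y^\rho$, integration by parts over one period gives
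$$Q(f)=\eta^2\int f^2-\rho\int_{\rm balls}g^2.$$
The last integral is Euclidean, with $g$ evaluated on the hemispheres. On the concentric balls of radius $\frac12$ we have $g^2\ge\frac34$, and these have total volume at least $4\eta V$. So $Q(f)\le\eta V-3\eta V\le-2\eta^2\int f^2$. Truncate $f$ in the variable $y$, and then multiply it by a slowly varying horizontal cutoff. This gives $\lambda_0(W\backslash\Hy^n)\le\rho^2-\eta^2$, and so $\delta(W)\ge\rho+\eta$ by (\ref{eq sullivan}).

\section{Proof of Proposition \ref{prop hardy}}\label{sec prop}

In this section the constants may depend on $N$. We first prove a Euclidean inequality and then transfer it by a conformal map.

\begin{lemma}\label{lem euclid}
Let $F$ be a finite linear reflection group in $\R^m$, with $m$ large. Let $q\in\R^m$ be orthogonal to all but at most $N$ simple roots, and put $r:=\dist(\cdot,Fq)$. Then every compactly supported Lipschitz function $\psi$ satisfies
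$$\int|\partial\psi|^2\ge cm^2\int\psi^2/r^2.$$
\end{lemma}

\begin{proof}
We first find vectors $u_1,\dots,u_k$ with $k\ge m-8N$ such that
\begin{itemize}
\item $\frac12\le|u_i|^2\le1$, and $\sum_i(u_i\cdot Z)^2\le|Z|^2$ for all $Z\in\R^m$;
\item each set $X_i:=\{u_i\cdot Z\mid Z\in Fq\}$ has at most $2N+2$ elements.
\end{itemize}
Decompose $\R^m$ into the fixed space of $F$ and the spans of the irreducible components of its root system. In the fixed space, and in each summand where $q$ has zero component, take an orthonormal basis. At most $N$ summands remain. Discard those of dimension at most $8$. The others have type $A$, $B$ or $D$, and there we take the standard coordinate vectors, projected to the summand in type $A$. Two consecutive coordinates of $q$ agree whenever $q$ is orthogonal to the corresponding simple root. So these coordinates take at most $N+1$ values, and $F$ permutes them up to sign.

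If $X\subset\R$ has at most $2N+2$ elements and $\mu>0$, then for compactly supported Lipschitz $\phi$
$$\int_\R\phi'^2+\mu^2\int_\R\dist(\cdot,X)^2\phi^2\ge c\mu\int_\R\phi^2.$$
Indeed, by scaling we may take $\mu=1$. Then $\dist(\cdot,X)\ge1$ on at least half of every interval of length $8N+8$, and we use the Poincar\'e inequality on such intervals.

Apply this on the lines parallel to $u_i$, with the coordinate $u_i\cdot Z$ and the set $X_i$, and sum over $i$. Since $\sum(u_i\cdot\partial\psi)^2\le|\partial\psi|^2$ and $\sum\dist(u_i\cdot Z,X_i)^2\le r(Z)^2$, we get
$$4\int|\partial\psi|^2+\mu^2\int r^2\psi^2\ge c\mu k\int\psi^2.$$
If $\psi$ vanishes where $r>s$, the choice $\mu=ck/(2s^2)$ gives $\int|\partial\psi|^2\ge cm^2s^{-2}\int\psi^2$.

For general $\psi$, take functions $\chi_a$ of $r$, for $a\in\mathbb Z$, supported in $2^{a-1}\le r\le2^{a+1}$, with $\sum\chi_a^2=1$ and $\sum|\partial\chi_a|^2\le C/r^2$. Then
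$$\int|\partial\psi|^2\ge\sum_a\int|\partial(\chi_a\psi)|^2-C\int\frac{\psi^2}{r^2}\ge(cm^2-C)\int\frac{\psi^2}{r^2}.\qedhere$$
\end{proof}

\noindent\emph{Proof of Proposition \ref{prop hardy}.} Let $F$ be the finite group. Choose coordinates in which it fixes $o=(1,0,\dots,0)$, and extend $f$ to an $F$-invariant function on $\Hy^n$. A point has capacity zero, so we may assume that $f$ vanishes near $o$. Put $m:=n+1$. For $(x,\varphi)\in\Hy^n\times S^1$ other than $(o,\pi)$ define
$$\omega:=\frac1{x_0+\cos\varphi},\qquad Z(x,\varphi):=\omega\cdot(x_1,\dots,x_n,\sin\varphi)\in\R^m.$$
The map $Z$ is $F$-equivariant, and a direct computation gives
\begin{equation}\label{eq conformal}
|Z-Z'|^2=2\omega\omega'\left(\cosh\dist(x,x')-\cos(\varphi-\varphi')\right).
\end{equation}
So $Z$ is an open embedding, and it pulls the Euclidean metric back to $\omega^2$ times the product metric. The product metric has scalar curvature $-n(n-1)$, so its conformal Laplacian is $-\Delta-\rho^2$. Note that $\rho=\frac{m-2}2$. Define $\psi$ by $\psi\circ Z=\omega^{-\rho}f$, and extend it by zero. By conformal invariance,
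$$\int_{\R^m}|\partial\psi|^2=2\pi\int_{\Hy^n}\left(|\nabla f|^2-\rho^2f^2\right).$$

The point $q:=Z(p,0)$ satisfies the hypothesis of Lemma \ref{lem euclid}. Hence the left side is at least
$$cn^2\int_{\R^m}\frac{\psi^2}{r^2}=cn^2\int_{\Hy^n\times S^1}\frac{\omega^2f^2}{r^2}.$$
Put $t:=\dist(x,p)$. Then $x_0+1\le e^t(p_0+1)\le2(p_0+1)\cosh t$, so by (\ref{eq conformal})
$$\frac{\omega^2}{r^2}\ge\frac{\omega^2}{|Z-q|^2}=\frac{p_0+1}{2(x_0+\cos\varphi)(\cosh t-\cos\varphi)}\ge\frac1{8\cosh^2t}.$$
The functions $f$, $\omega$ and $r$ are $F$-invariant. So we may first replace $\Hy^n$ by $P$ in both integrals and then insert this bound. This proves the proposition. \qed

\end{document}
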